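\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Eh}{\hat{\mathbb E}}
\newcommand{\pr}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\bP}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\SP}{\mathrm{SP}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\Po}{\mathrm{Po}}
\newcommand{\dc}{d_{\mathrm{cond}}}
\newcommand{\bck}[1]{\left\langle#1\right\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\artanh}{artanh}

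\begin{document}
\title{Charting the condensed phase of the diluted $k$-spin model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cavity method predicts that beyond the condensation threshold the Gibbs measure of a diluted mean-field model is dominated by a bounded number of pure states. Their weights should follow a Poisson--Dirichlet law, and their marginals should solve the one-step replica symmetry breaking equations [Krzakala et al.: PNAS 2007]. We prove this prediction for the diluted $k$-spin model, including $k$-XORSAT at positive temperature, for large even $k$. We determine the free energy, the limiting law of the weights, the overlaps and the marginals of the pure states. The results concern the model itself, with no perturbation of the Hamiltonian, and hold along the full sequence of system sizes.
\end{abstract}
\maketitle

\section{Introduction}

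\subsection{Beyond the condensation threshold}
Krzakala, Montanari, Ricci-Tersenghi, Semerjian and Zdeborov\'a \cite{pnas} predicted how the Gibbs measure of a spin system on a sparse random graph changes as the average degree $d$ grows. The central event is the \emph{condensation transition} at a degree $\dc$. For a broad class of models this threshold was located in \cite{CKPZ,CEJKK}. Moreover, Coja-Oghlan, Efthymiou, Jaafari, Kang and Kapetanopoulos \cite{CEJKK} proved that two Gibbs samples are nearly orthogonal below $\dc$, and that this fails at some degrees arbitrarily close above it.

The prediction for $d>\dc$ is far more specific. When the transition is discontinuous, the model should enter a phase of \emph{one-step replica symmetry breaking} (`1RSB') with three features.
\begin{itemize}
\item The Gibbs measure splits into mutually orthogonal pure states. Their weights converge to a Poisson--Dirichlet law $\PD(\theta)$ with $0<\theta<1$.
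\item At each vertex the marginals of the different states are independent samples from a distribution, the \emph{survey}, which solves a recursion on a random tree.
\item The free energy is the minimum of the 1RSB functional of M\'ezard and Parisi \cite{MP}, and $\theta$ is the minimizer.
\end{itemize}
Recall that $\PD(\theta)$ is the law of the decreasing sequence $(z_i/\sum_jz_j)_{i\ge1}$, where $(z_i)$ is a Poisson process on $(0,\infty)$ with intensity $z^{-1-\theta}\dd z$.

To our knowledge, the Poisson--Dirichlet law has not been established for any unperturbed diluted model. Nor has the 1RSB formula been proved in a condensed phase at positive temperature on a binomial random hypergraph. Here we prove all three statements for the first example of \cite{CEJKK}, provided that the arity is large and even.

\subsection{The diluted $k$-spin model}
Include each $k$-subset of $[n]$ as an edge independently with probability $d/\binom{n-1}{k-1}$, and give each edge $e$ an independent standard Gaussian coupling $J_e$. With $\sigma_e=\prod_{v\in e}\sigma_v$, the Gibbs measure at inverse temperature $\beta>0$ is
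\begin{equation}\label{eqGibbs}
\mu(\sigma)=\frac{e^{\beta H(\sigma)}}{Z},\qquad H(\sigma)=\sum_eJ_e\sigma_e\qquad(\sigma\in\{\pm1\}^n).
\end{equation}
By \cite[Theorem 1.1]{CEJKK}, $n^{-1}\E\ln Z$ converges to $\ln2+\frac dk\E\ln\cosh(\beta J)$ if and only if $d\le\dc(k,\beta)$. The \emph{overlap} of $\sigma$ and $\tau$ is $R(\sigma,\tau)=n^{-1}\sum_v\sigma_v\tau_v$. For even $k$ we have $\mu(\sigma)=\mu(-\sigma)$, so pure states come in mirror pairs.

\begin{theorem}\label{ThmIntro}
For all $\beta,A>0$ there is $k_0$ such that the following holds for all even $k\ge k_0$ and all $\dc(k,\beta)<d\le Ak$. There are numbers $\theta,q\in(0,1)$ and random sets $C_1,C_2,\ldots\subset\{\pm1\}^n$, with $C_1,-C_1,C_2,-C_2,\ldots$ pairwise disjoint, such that
\[(2\mu(C_i))_{i\ge1}\ \longrightarrow\ \PD(\theta)\qquad\text{in distribution.}\]
For fixed $i,j$ the overlap of independent samples from $\mu(\cdot|C_i)$ and $\mu(\cdot|C_j)$ tends to $q\one\{i=j\}$ in probability. Moreover, $n^{-1}\E\ln Z$ converges to the 1RSB formula.
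\end{theorem}

In particular, the law of the overlap of two Gibbs samples converges to $\theta\delta_0+\frac{1-\theta}2(\delta_q+\delta_{-q})$. The threshold $\dc(k,\beta)$ is of order $k$ (Remark \ref{RemRange}). Hence for large $A$ the theorem covers an interval that begins exactly at $\dc$.

\subsection{The $k$-XORSAT model}
If the couplings are uniform on $\{\pm1\}$, then the edges are random parity equations, and \eqref{eqGibbs} penalizes each violated equation by a factor $e^{-2\beta}$. Our results apply to this model as well.

\section{Main results}

\subsection{Surveys}
Let $J$ be a symmetric random variable that is not almost surely zero and satisfies $\E e^{\lambda|J|}<\infty$ for all $\lambda$. Let $k$ be even and set $\alpha=d/k$. The hypergraph $G=G_n$ on $[n]$ has $\Po(\alpha n)$ edges. These are independent uniformly random $k$-subsets, with couplings that are independent copies of $J$. The Gibbs measure is \eqref{eqGibbs}. For $k\ge4$ this model can be coupled with the binomial one so that the expected number of differing edges is $o(1)$.

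A \emph{star} $S$ consists of a root and $\Po(d)$ edges $a$. Each edge has an independent coupling $J_a$ and $k-1$ leaves. Given values $m_{ai}\in[-1,1]$ at the leaves, put $y_a=\prod_im_{ai}$, $t_a=\tanh(\beta J_a)$ and
\begin{equation}\label{eqBP}
X=\frac12\sum_{s=\pm1}\prod_a\bigl(\cosh\beta J_a+sy_a\sinh\beta J_a\bigr),\qquad m_0=\tanh\sum_a\artanh(t_ay_a).
\end{equation}
Similarly, for a single edge with coupling $J$ and values $m_1,\ldots,m_k$ put $y=\prod_im_i$, $t=\tanh(\beta J)$ and
\[W=\cosh\beta J+y\sinh\beta J.\]

A \emph{survey} is a probability measure on $[-1,1]$. Given surveys $\bP=(P_{ai})$ at the leaves and $\theta\in(0,1]$, let $\SP_\theta(\bP)$ be the law of $m_0$ under the probability measure proportional to $X^\theta\prod_{a,i}P_{ai}(\mathrm dm_{ai})$. For a distribution $\pi$ on surveys the \emph{1RSB functional} is
\[
\Phi(\theta,\pi)=\ln2+\frac1\theta\E\ln\int X^\theta\dd\bP-\frac{\alpha(k-1)}\theta\E\ln\int W^\theta\dd\bP.
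\]
Here each integral is over a product of independent surveys drawn from $\pi$.

Let $T$ be the Galton--Watson hypertree in which every vertex is the root of an independent star. Let $\nu$ be the uniform distribution on $\{\pm1\}$. Place the survey $\nu$ at all vertices of depth $\ell$ and apply $\SP_\theta$ up to the root. We write $P_\theta(T)$ for the limit in probability as $\ell\to\infty$, if it exists, and $\pi_\theta$ for its law.

\subsection{Results}

\begin{theorem}\label{ThmF}
For every $J$ as above and every $A>1$ there are $\theta_0>0$ and $k_0$ such that the following holds for all even $k\ge k_0$ and all $\alpha,\beta\in[1/A,A]$. The survey $P_\theta(T)$ exists for all $\theta\in[\theta_0,1]$. The function $\theta\mapsto\Phi(\theta,\pi_\theta)$ has a unique minimizer $\theta_*$ on $[\theta_0,1]$, and
\[\lim_{n\to\infty}\frac1n\E\ln Z=\Phi(\theta_*,\pi_{\theta_*})=\inf_{\theta\in(0,1],\,\pi}\Phi(\theta,\pi).\]
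Furthermore, $\theta_*<1$ if and only if this limit is smaller than $\ln2+\alpha\E\ln\cosh(\beta J)$.
\end{theorem}

\begin{theorem}\label{ThmPD}
In the setting of Theorem \ref{ThmF}, if $\theta_*=1$ then the overlap of two Gibbs samples tends to $0$ in probability. If $\theta_*<1$, let $q=\E\int m^2\,P_{\theta_*}(T)(\mathrm dm)$. Then there are sets $C_1,C_2,\ldots$, depending on $G$ and on auxiliary randomness, such that $C_1,-C_1,C_2,-C_2,\ldots$ are pairwise disjoint and the following holds as $n\to\infty$.
\begin{enumerate}
\item The sequence $(2\mu(C_i))_{i\ge1}$ converges in distribution to $\PD(\theta_*)$.
\item For fixed $i,j$ the overlap of independent samples from $\mu(\cdot|C_i)$ and $\mu(\cdot|C_j)$ tends to $q\one\{i=j\}$ in probability.
\item For fixed $r$ the empirical distribution over $v\in[n]$ of the vector of means $(\mu(\sigma_v|C_i))_{i\le r}$ converges weakly in probability to $\E[P_{\theta_*}(T)^{\otimes r}]$.
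\end{enumerate}
\end{theorem}

Theorem \ref{ThmIntro} follows from these two theorems, \cite[Theorem 1.1]{CEJKK} and Remark \ref{RemRange}.

\subsection{Discussion and related work}
The 1RSB cavity method is due to M\'ezard and Parisi \cite{MP}; see \cite{FLRZ} for the present model. Franz and Leone \cite{FL} and Panchenko and Talagrand \cite{PT} proved that it yields upper bounds on the free energy. The full M\'ezard--Parisi formula has recently been proved for diluted even-arity models \cite{OAI}; see also \cite{Pan26}. That formula is an infimum over hierarchies of arbitrary depth. It does not say how many levels are needed at given parameters, and we do not use it. Panchenko \cite{Pan14} analysed a perturbed diluted $p$-spin model under the \emph{assumption} that the overlap takes two values.

The closest unconditional results concern hard constraints of large arity. Ding, Sly and Sun \cite{DSS} proved the 1RSB prediction for the $k$-SAT threshold. For random \emph{regular} NAE-SAT, Sly, Sun and Zhang \cite{SSZ} obtained the 1RSB free energy. Nam, Sly and Sohn \cite{NSS} then showed that boundedly many clusters dominate and that the overlap takes two values, leaving the Poisson--Dirichlet law open. These proofs count clusters through frozen variables, which do not exist at positive temperature. For fully connected models, one-step structure was established by Talagrand \cite{Tal} for Ising spins and large $p$, and by Subag \cite{Sub} for spherical spins.

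We borrow several ideas. Following Talagrand, we start from a gap in the overlap and sharpen it by the cavity method. We use Panchenko's spin distributions \cite{Pan13}, his invariance principle \cite[Chapter 2]{PanBook}, the Aizenman--Sims--Starr scheme \cite{ASS}, and identities of the type introduced by Ghirlanda and Guerra \cite{GG} and by Aizenman and Contucci \cite{AC}. Ghirlanda--Guerra identities are usually enforced by perturbing the Hamiltonian. The main new observation here is that a sparse hypergraph supplies the perturbation itself, in the form of long chains of edges joined at vertices of degree two.

The restriction to large $k$ is essential to our proof, and $k_0$ depends on $A$. We do not treat small or odd $k$, zero temperature, $k$-SAT or graph coloring.

\section{Proof strategy}\label{SecStrategy}

\noindent\emph{From here on $\alpha,\beta\in[1/A,A]$ and $k$ is even and large. The letters $c,C$ denote positive constants that depend only on $J$ and $A$, and $K_a$ denotes a quantity of the form $Ce^{C|J_a|}$. Their values may change from line to line.}

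\subsection{A gap in the overlap}
Let $\sigma^1,\sigma^2,\ldots$ be independent samples from $\mu$, called \emph{replicas}. We write $\bck\cdot$ for the average over them and $R_{ll'}=R(\sigma^l,\sigma^{l'})$. Moment calculations are used only for the following rough statement.

\begin{proposition}\label{PropGap}
There is $c>0$ such that, with $\delta=e^{-ck}$,
\[\E\bck{\one\{\delta<|R_{12}|<1-\delta\}}\to0\qquad\text{and}\qquad\E\bck{\one\{H(\sigma^1)<cn\}}\to0.\]
\end{proposition}

We keep this $\delta$ for the rest of the paper.

\subsection{Limits and pure states}
Consider the array that consists of the spins $\sigma_i^l$, the rooted neighborhoods $T_i$ of the vertices, and the \emph{marks} of each replica. The marks of $\sigma^l$ are $H(\sigma^l)/n$ and the statistics $U_2(\sigma^l),U_3(\sigma^l),\ldots$ defined in Section \ref{SecChains}. The array is tight. We call any subsequential limit in distribution a \emph{limit}.

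By the Aldous--Hoover theorem a limit can be generated as follows (cf.\ \cite{Pan13}). First draw a random tree-valued function $T(\cdot)$ on $[0,1]$ and a random probability measure $\cG$ on the set of $m\in L^2[0,1]$ with $|m|\le1$. Such functions $m$ are called \emph{states}. Then draw states $m^1,m^2,\ldots$ independently from $\cG$, along with their marks, and draw independent uniform \emph{sites} $x_i\in[0,1]$. Finally, set $T_i=T(x_i)$ and draw the spins $\sigma_i^l$ independently with means $m^l(x_i)$.

Almost surely $T(x)$ has the Galton--Watson law for uniform $x$, and $\cG$ is invariant under $m\mapsto-m$. The overlaps converge jointly with the array to $R_{ll'}=\int m^lm^{l'}\dd x$. We write $\bck\cdot$ for averages over $\cG$ as well, and $\cE$ for the limit of $H(\sigma^1)/n$. Call a state \emph{frozen} if $\|m\|_2^2\ge1-\delta$.

\begin{proposition}\label{PropPure}
In every limit, almost surely, each state in the support of $\cG$ is either $0$ or frozen. Any two states $m\ne\pm m'$ in the support satisfy $|\int mm'|\le\delta$.
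\end{proposition}

Thus the frozen states are atoms. We call a pair $\{m,-m\}$ of frozen states a \emph{lump}.

\subsection{The weights}
In the next statement $\bck W$ is the average of $W$ over a state $m$, evaluated at $k$ fresh sites. The derivative $\partial_\beta$ acts on $W$ only.

\begin{proposition}\label{PropPD}
There is $\theta_0=\theta_0(J,A)>0$ such that in every limit there is a random variable $\theta\in[\theta_0,1]$ with the following properties. If $\theta=1$, then $\cG=\delta_0$. Given $\theta<1$, the measure $\cG$ is carried by lumps, whose weights have law $\PD(\theta)$. Furthermore,
\begin{equation}\label{eqEnergy}
\E[\cE\,|\,\theta]=\alpha\,\E[\partial_\beta\ln\bck W\,|\,\theta].
\end{equation}
\end{proposition}

\subsection{The marginals}
Let $D(P,P')$ be the $1$-Wasserstein distance between surveys, and put $D(P)=D(P,\nu)$. With $k$ independent surveys drawn from $\pi_\theta$, define
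\begin{equation}\label{eqe}
e(\theta)=\alpha\,\E\left[J\,\frac{\int W^\theta\frac{t+y}{1+ty}\dd\bP}{\int W^\theta\dd\bP}\right].
\end{equation}

\begin{proposition}\label{PropSP}
For $\theta\in[\theta_0,1]$ the survey $P_\theta(T)$ exists and is symmetric. It equals $\SP_\theta$ applied to the surveys of the subtrees at depth one. Moreover,
\[\E D(P_\theta(T))\le e^{-ck},\qquad\E D(P_\theta(T),P_{\theta'}(T))\le e^{-ck}|\theta-\theta'|,\]
and $e(\theta)$ is strictly increasing on $[\theta_0,1]$.
\end{proposition}

\begin{proposition}\label{PropInd}
In every limit the following holds almost surely on the event $\theta<1$. If $m_1,\ldots,m_r$ belong to distinct lumps and $x$ is uniform, then given $T(x)$ the values $m_1(x),\ldots,m_r(x)$ are independent with law $P_\theta(T(x))$.
\end{proposition}

\subsection{The Parisi parameter}
So far $\theta$ may be random and may depend on the subsequence. To determine it we use the 1RSB interpolation bound \cite{FL,PT}. For even $k$, symmetric integrable couplings, any $\beta>0$, any $\theta\in(0,1]$ and any $\pi$, it states that
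\begin{equation}\label{eqPT}
\limsup_{n\to\infty}\tfrac1n\E\ln Z\le\Phi(\theta,\pi).
\end{equation}
The model in \cite{PT} allows repeated vertices within an edge, which affects only $O(1)$ edges in expectation. We also use a standard identity \cite[Chapter 2]{PanBook}. If $(w_i)$ has law $\PD(\theta)$, and $Y_i$ are i.i.d., independent of $(w_i)$ and bounded away from $0$ and $\infty$, then
\begin{equation}\label{eqPDavg}
\E\ln\sum_iw_iY_i=\theta^{-1}\ln\E Y_1^\theta.
\end{equation}

\begin{proof}[Proof of Theorem \ref{ThmF}]
Obtain $G'$ from $G_n$ by deleting vertex $n$ and its edges. Then $G_n$ is $G'$ plus a star, and $G_{n-1}$ is distributed as $G'$ plus $\Po(\alpha(k-1))$ random edges. Adding boundedly many random edges changes the law of $G'$ by $o(1)$ in total variation. Hence, along any subsequence on which the array of $G'$ converges, it converges to a limit in the above sense, and
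\begin{equation}\label{eqASS}
\E\ln Z(G_n)-\E\ln Z(G_{n-1})\ \to\ \ln2+\E\ln\bck X-\alpha(k-1)\E\ln\bck W.
\end{equation}
Here $X$ and $W$ are evaluated at fresh sites. Both are unchanged under $m\mapsto-m$.

Condition on $\theta<1$, on the couplings of the new edges and on the trees at the fresh sites. By Proposition \ref{PropInd} the values of $X$ on the lumps are then i.i.d.\ and independent of the weights, and the same is true of $W$. So by \eqref{eqPDavg} the right side of \eqref{eqASS} equals $\E\Phi(\theta,\pi_\theta)$. The case $\theta=1$ is included, because both $\cG=\delta_0$ and symmetric surveys give the value
\[\Phi(1,\pi_1)=\ln2+\alpha\E\ln\cosh(\beta J).\]
By Proposition \ref{PropSP} the function $\theta\mapsto\Phi(\theta,\pi_\theta)$ is continuous. Let $\theta_*$ be any minimizer. Summing the increments gives $\liminf n^{-1}\E\ln Z\ge\Phi(\theta_*,\pi_{\theta_*})$. Together with \eqref{eqPT} this proves the formula.

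Now fix $(\theta_*,\pi_{\theta_*})$ and regard $\Phi$ as a function $\phi$ of the inverse temperature alone. Adding an edge to a star multiplies $X$ by $W$, with the old value $m_0$ as the first argument of $W$. Also, $\SP_{\theta_*}$ preserves $\pi_{\theta_*}$. So by the Mecke formula the star term contributes $ke(\theta_*)$ to $\phi'(\beta)$, while the edge term contributes $-(k-1)e(\theta_*)$. Thus $\phi'(\beta)=e(\theta_*)$.

By \eqref{eqPT} and the Efron--Stein inequality, for each $\beta'$ we have $n^{-1}\ln Z(\beta')\le\phi(\beta')+o(1)$ with high probability. Equality holds at $\beta'=\beta$. Since $\bck{e^{uH}}=Z(\beta+u)/Z(\beta)$, Chernoff's bound with small $u$ of either sign shows that $H(\sigma^1)/n\to e(\theta_*)$ in probability.

On the other hand, \eqref{eqEnergy}, Proposition \ref{PropInd} and \eqref{eqPDavg} give $\E[\cE|\theta]=e(\theta)$ in every limit. As $e$ is strictly increasing,
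\begin{equation}\label{eqtheta}
\theta=\theta_*\quad\text{almost surely, in every limit.}
\end{equation}
This holds for every minimizer $\theta_*$, so the minimizer is unique. The last assertion follows from uniqueness and the value of $\Phi(1,\pi_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmPD}]
By \eqref{eqtheta} and Propositions \ref{PropPD} and \ref{PropInd}, all limits of the spin array coincide. If $\theta_*=1$, then $\cG=\delta_0$ and the overlap vanishes.

Otherwise draw $\tau^1,\tau^2,\ldots$ independently from $\mu$, and put
\[B_l=\{\sigma:R(\sigma,\tau^l)>1/2\},\qquad C_l'=B_l\setminus\bigcup_{l'<l}(B_{l'}\cup-B_{l'}).\]
In the limit all overlaps lie in $\{0,\pm q\}$, and $q\ge1-\delta$. So $C_l'$ corresponds to the state of $\tau^l$ if its lump has not appeared before, and it has weight zero otherwise.

Fix $L$. The joint moments of the weights of $C'_1,\ldots,C'_L$, and of the overlaps and multi-overlaps of samples restricted to these sets, are expectations over finitely many replicas. They therefore converge. As $L\to\infty$ every lump is discovered. Hence (1)--(3) hold for $C_1',\ldots,C'_{L_n}$ sorted by weight and followed by empty sets, provided that $L_n\to\infty$ slowly enough.
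\end{proof}

\subsection*{Organization}
Section \ref{SecStart} sets up the cavity computation. Sections \ref{SecGap}, \ref{SecPure}, \ref{SecChains}, \ref{SecSP} and \ref{SecInd} prove Propositions \ref{PropGap}, \ref{PropPure}, \ref{PropPD}, \ref{PropSP} and \ref{PropInd}, in this order.

\section{Getting started}\label{SecStart}

We only use functions of $(\cG,T(\cdot),m^1,m^2,\ldots)$ and of sampled sites that are invariant under measure-preserving relabelling of $[0,1]$. These are measurable functions of the array. Indeed, inner products are recovered by averaging over sites, and they determine distances because each sampled state lies in the closed span of the others. The value $m^l(x_i)$ is recovered by averaging $\sigma_i^{l'}$ over the replicas $l'$ whose states lie in the same cell as $m^l$, for finer and finer partitions of the support. Consequently, an identity between laws of arrays applies to all such functions.

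\subsection{Adding a vertex}
Fix a limit $\cG$. Pass to a further subsequence on which $G'$, the hypergraph without vertex $n$, has a limit $\cG'$, with averages $\bck\cdot'$. Attach an independent star whose leaves are fresh sites $x_{ai}$. For a state $m$ define $X(m)$ and $m_0$ by \eqref{eqBP} with $m_{ai}=m(x_{ai})$. Let $T_0$ be the star with the trees $T(x_{ai})$ attached to its leaves.

\begin{lemma}\label{LemCavity}
The spins and trees of the limit $\cG$, with one additional site $0$, can be generated as follows. Draw the states from $X\cG'/\bck X'$. Give site $0$ the tree $T_0$, and give it mean spin $m_0$ in state $m$.
\end{lemma}
\begin{proof}
Let vertex $n$ play the role of site $0$ and sum over its spin. Given the star, any spin moment of $G_n$ becomes a ratio of Gibbs averages in $G'$ of bounded functions of finitely many spins. The denominator is bounded away from $0$. Approximating its reciprocal by polynomials, we may pass to the limit. Finally integrate out the spins of the leaves given the states. This yields \eqref{eqBP}, because the weight of the star is multilinear in these spins.
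\end{proof}

For a function of the star and of $r$ states we write
\[\Eh[\,\cdot\,]=\E\Bigl\langle\,\cdot\,\prod_{l\le r}\frac{X(m^l)}{\bck X'}\Bigr\rangle'.\]
Call a function of $(\cG,m^1,\ldots,m^r)$ \emph{conserved} if it does not change when $\cG$ is reweighted by a density bounded away from $0$ and $\infty$. For conserved $\chi$, Lemma \ref{LemCavity} gives
\begin{equation}\label{eqCav}
\E\bck{\chi\,f(T(x_0),m^1(x_0),\ldots,m^r(x_0))}=\Eh\bigl[\chi\,f(T_0,m_0^1,\ldots,m_0^r)\bigr].
\end{equation}

\subsection{Removing an edge}
Adding an edge $a$ to the star changes $X$ by a factor between $e^{-\beta|J_a|}$ and $e^{\beta|J_a|}$. So for $r\le2$ the density $\rho$ that defines $\Eh$ satisfies
\begin{equation}\label{eqDist}
\rho(S+a)\le K_a\,\rho(S).
\end{equation}
Whenever \eqref{eqDist} holds, the Mecke formula gives, for $f,g\ge0$,
\begin{equation}\label{eqMecke}
\Eh\sum_{a\in S}g(a)f(S-a)\le d\;\Eh\bigl[f(S)\,\E_a[K_ag(a)]\bigr].
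\end{equation}
Here $\E_a$ averages over the coupling and the sites of one fresh edge, with no reweighting. All moments of $K_a$ are bounded by constants, and $d\le Ak$.

\section{The overlap gap}\label{SecGap}

\noindent\emph{In this section we condition on the number of edges and on the values $|J_e|$. We assume that the empirical averages used below converge to their means, as they do with high probability.}

\medskip
Let $\Lambda(s)=\E\ln\cosh(sJ)$ and $\Sigma(s)=\ln2+\alpha\Lambda(s)-\alpha s\Lambda'(s)$. The function $\Sigma$ decreases from $\ln2$. Let $s$ be the largest number in $[0,\beta]$ with $\Sigma(s)\ge0$. Then $s\ge c$. Put
\[L=\ln2+\alpha\Lambda(s),\qquad F_0=\beta L/s=\Sigma(s)+\alpha\beta\Lambda'(s).\]
The last equality holds because $s=\beta$ or $\Sigma(s)=0$.

If $\sigma,\tau$ have overlap $r$, then $\sigma_e\tau_e$ has mean $r^k+O(1/n)$. Averaging over the edges and the signs of the couplings, we get
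\begin{equation}\label{eqTwo}
\E e^{s(H(\sigma)+H(\tau))}\le e^{n(2\alpha\Lambda(s)+\alpha r^k+o(1))},\qquad
\E e^{s(H(\sigma)+H(\tau))/2}\le e^{n(\alpha\Lambda(s)-c_1(1-r^k)+o(1))},
\end{equation}
where $c_1=\frac\alpha2\E[1-\sech(sJ)]\ge c$. There are at most $2^ne^{nh(r)}$ such pairs, where $h(r)$ is the entropy of a sign with mean $r$. Define
\[f_1(r)=h(r)-\ln2+\alpha r^k,\qquad f_2(r)=h(r)-c_1(1-r^k),\qquad f=\min\{f_1,f_2\}.\]

\begin{lemma}\label{Lemf}
We have $f\le e^{-ck}$ on $[-1,1]$. Moreover, $f(r)\le-\gamma^2/4$ whenever $e^{-ck}\le\gamma\le|r|\le1-\gamma$.
\end{lemma}
\begin{proof}
Choose a constant $B$ with $\alpha e^{-B/2}\le1/4$. If $|r|\le1-B/k$, then $\alpha r^k\le r^2/4$. Since $h(r)\le\ln2-r^2/2$, this gives $f_1(r)\le-r^2/4$.

If $x=1-|r|\le B/k$, then $1-r^k\ge ckx$. Hence $f_2(r)\le x(\ln(6/x)-c_2k)$ for a constant $c_2>0$. This is at most $-x$ if $x\ge e^{-c_2k/2}$, and at most $e^{-c_2k/4}$ otherwise.
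\end{proof}

\begin{proof}[Proof of Proposition \ref{PropGap}]
Let $N$ count the $\sigma$ with $|H(\sigma)-\sum_eJ_e\tanh(sJ_e)|\le n^{2/3}$. Exponential tilting gives $\E N=e^{n\Sigma(s)+o(n)}$. By \eqref{eqTwo} and Markov's inequality, the pairs with overlap $r$ contribute at most
\[\exp\bigl(n\min\{2\Sigma(s)+f_1(r),\ \Sigma(s)+f_2(r)\}+o(n)\bigr)\]
to $\E N^2$. As $\Sigma(s)\ge0$, Lemma \ref{Lemf} and the Paley--Zygmund inequality give $\pr[N\ge\E N/2]\ge\exp(-2e^{-ck}n)$. On this event $\ln Z\ge nF_0-o(n)$. Resampling an edge changes $\ln Z$ by at most $2\beta|J_e|$. So Azuma's inequality shows that with high probability
\begin{equation}\label{eqLower}
\ln Z\ge n(F_0-\eta),\qquad\text{where }\eta=e^{-ck}\text{ for a smaller }c.
\end{equation}

Assume \eqref{eqLower}. Then $\mu(\sigma)^{s/\beta}\le e^{sH(\sigma)-n(L-\eta)}$. The number $\mu(\sigma)\mu(\tau)\le1$ is bounded by its powers with exponents $s/\beta$ and $s/(2\beta)$. Applying \eqref{eqTwo} to these two bounds, we find that on the event \eqref{eqLower} the expected $\mu^{\otimes2}$-measure of the pairs with overlap $r$ is at most $e^{n(f(r)+2\eta+o(1))}$. The first assertion follows from Lemma \ref{Lemf}, for any $\delta=e^{-ck}$ that exceeds both $4\sqrt\eta$ and the cutoff in that lemma.

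Finally, $F_0\ge L\ge\ln2+c$. The configurations with $H(\sigma)<c'n$ contribute at most $2^ne^{\beta c'n}$ to $Z$. For small $c'$ this is negligible by \eqref{eqLower}.
\end{proof}

\begin{remark}\label{RemRange}
If $\alpha\le1/4$, then $s=\beta$ and $f\le0$, so the above argument gives $n^{-1}\E\ln Z\to\ln2+\alpha\Lambda(\beta)$. If $\Sigma(\beta)<0$, then Markov's inequality applied to $Z^{s/\beta}\le\sum_\sigma e^{sH(\sigma)}$ bounds the free energy by $F_0<\ln2+\alpha\Lambda(\beta)$. Hence $k/4\le\dc\le k\ln2/(\beta\Lambda'(\beta)-\Lambda(\beta))$.
\end{remark}

\section{Pure states}\label{SecPure}

\begin{proof}[Proof of Proposition \ref{PropPure}]
By Proposition \ref{PropGap} and continuity, almost surely no two states in the support of $\cG$, equal or not, have an inner product with absolute value in $(\delta,1-\delta)$. In particular, each state in the support is frozen or satisfies $\|m\|_2^2\le\delta$.

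Let $\chi=\one\{\|m\|_2^2\le\delta\}$. We have $|m_0|\le\beta\sum_a|J_ay_a|$. So \eqref{eqCav} and \eqref{eqMecke} give
\[\E\bck{\chi\|m\|_1}=\Eh[\chi|m_0|]\le Ck\,\Eh[\chi\|m\|_1^{k-1}]\le Ck\,\delta^{(k-2)/2}\,\E\bck{\chi\|m\|_1}.\]
Hence almost all states that are not frozen vanish.

Next let $\chi=\one\{R_{12}\ge1-\delta\}$ and $\Delta=\|m^1-m^2\|_1$. If $\chi=1$, then both states are frozen and $\Delta\le\sqrt{2\delta}$. Put
\[\Gamma(S)=\sum_{a\in S}K_a|y_a^1-y_a^2|,\qquad\omega(S)=1-(m_0^1)^2.\]
Replace $y_a^1$ by $y_a^2$ one edge at a time. The step at $a$ changes $m_0$ by at most $K_a|y_a^1-y_a^2|\sech^2(h)$, where $h$ is the current sum of the terms $\artanh(t_by_b)$ over $b\ne a$. Since $\sech^2$ is $1$-Lipschitz,
\[|m_0^1-m_0^2|\le\sum_aK_a|y_a^1-y_a^2|\,\bigl(\omega(S-a)+\Gamma(S-a)\bigr).\]
A fresh edge satisfies $\E_a[K_a|y_a^1-y_a^2|]\le Ck\Delta$. Applying \eqref{eqMecke} twice, we obtain
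\[\E\bck{\chi\Delta}\le Ck^2\,\Eh[\chi\Delta\,\omega(S)]+Ck^4\,\Eh[\chi\Delta^2].\]
By \eqref{eqCav}, $\Eh[\chi\Delta\,\omega(S)]=\E\langle\chi\Delta(1-\|m^1\|_2^2)\rangle\le\delta\,\E\bck{\chi\Delta}$. Therefore $\E\bck{\chi\Delta}\le Ck^4\sqrt\delta\,\E\bck{\chi\Delta}$, which forces $\chi\Delta=0$ almost surely. So each frozen state in the support is an isolated atom. By the symmetry of $\cG$ the same argument covers $R_{12}\le-1+\delta$.
\end{proof}

\section{Chains and the Poisson--Dirichlet law}\label{SecChains}

\subsection{Outline}
A long chain of edges acts on the remaining spins as one very weak edge of very high arity. Such an edge distinguishes equal lumps from different ones. For each length, $G$ contains linearly many chains, and this yields exact identities for the weights.

Fix $b$ with $\pr[0<|J|\le b]>0$ and let $\eps=\tanh(Ab)<1$. For $\ell\ge2$, an \emph{$\ell$-chain} is a sequence $Q=(e_1,\ldots,e_\ell)$ of edges with the following properties.
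\begin{itemize}
\item All couplings satisfy $0<|J_{e_i}|\le b$.
\item Consecutive edges share exactly one vertex, called a \emph{link}, and all other pairs of edges are disjoint.
\item Every link has degree two in $G$.
\end{itemize}
Let $\partial Q$ be the set of the other vertices of $Q$. Its size is the even number
\[p=p(\ell)=\ell(k-2)+2.\]
Put $\tau_Q=\prod_i\tanh(\beta J_{e_i})$. Summing $\prod_ie^{\beta J_{e_i}\sigma_{e_i}}$ over the spins of the links gives a constant multiple of $1+\tau_Q\sigma_{\partial Q}$. The law of $\tau=\tau_Q$ is symmetric, and $|\tau|\le\eps^\ell$.

Let $N_\ell=\Theta(n)$ be the expected number of $\ell$-chains. The chain marks are
\[U_\ell(\sigma)=\frac1{N_\ell\,\E\tau^2}\sum_Q\tau_Q\sigma_{\partial Q}.\]
In a limit, write $V_\ell^l$ for the limit of $1-U_\ell(\sigma^l)$. Let $\cF_r$ be generated by the trees and by the spins and chain marks of the first $r$ replicas.

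\begin{lemma}\label{LemChain}
In every limit, almost surely,
\begin{equation}\label{eqChain1}
\Bigl|V_\ell^1+\sum_{l=2}^rR_{1l}^p-r\,\E[R_{1,r+1}^p\,|\,\cF_r]\Bigr|\le C_r\eps^\ell,
\end{equation}
where $C_r$ does not depend on $\ell$. Moreover,
\begin{equation}\label{eqChain2}
\E(V_\ell^1-V_\ell^2)^2\le C\eps^\ell.
\end{equation}
\end{lemma}
\begin{proof}
Fix $\ell$ and let $n\to\infty$. The number of chains is $(1+o(1))N_\ell$ in $L^2$, and $G$ has $(e^{-d}+o(1))n$ isolated vertices. So the multivariate Mecke formula gives, for bounded $F$,
\begin{equation}\label{eqChainMecke}
N_\ell^{-1}\,\E\sum_QF(G,Q)=\E F(G+Q,Q)+o(1).
\end{equation}
On the right, $Q$ is a new chain with fresh couplings. Its links are random isolated vertices of $G$, and $\partial Q$ is uniformly random.

Let $f$ be a bounded continuous function of finitely many of the variables that generate $\cF_r$. Adding $Q$ changes each chain mark by $o(1)$, uniformly in $\sigma$. With high probability it does not touch the fixed neighborhoods on which $f$ depends. Thus \eqref{eqChainMecke} yields
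\[\E\bck{fU_\ell(\sigma^1)}=\frac1{\E\tau^2}\,\E\left[\tau\,\frac{\langle f\sigma^1_{\partial Q}\prod_{l\le r}(1+\tau\sigma^l_{\partial Q})\rangle}{\bck{1+\tau\sigma_{\partial Q}}^r}\right]+o(1).\]
Expand the ratio in $\tau$. The constant term disappears because $\E\tau=0$. The remainder after the linear term is at most $C_r\tau^2\bck{|f|}$. Averaging $\sigma^1_{\partial Q}\sigma^l_{\partial Q}$ over $\partial Q$ gives $R_{1l}^p+o(1)$, where $R_{11}=1$. So in the limit
\[\Bigl|\E\Bigl[f\Bigl(V_\ell^1+\sum_{l=2}^rR_{1l}^p-rR^p_{1,r+1}\Bigr)\Bigr]\Bigr|\le C_r\eps^\ell\,\E|f|.\]
This extends to all bounded $\cF_r$-measurable $f$ and proves \eqref{eqChain1}. In particular $|V_\ell^1|\le C$.

Now let $r=1$ and apply \eqref{eqChainMecke} to $F=\bck f$. After symmetrizing in $\tau$ we get
\[o(1)=\E\left[\tau^2\,\frac{\bck{\sigma_{\partial Q}}\bigl(\bck{f\sigma_{\partial Q}}-\bck f\bck{\sigma_{\partial Q}}\bigr)}{1-\tau^2\bck{\sigma_{\partial Q}}^2}\right].\]
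Hence in the limit $|\E[f(R_{12}^p-R_{23}^p)]|\le C\eps^{2\ell}\E|f|$. Take $f=V_\ell^1$ here, and use \eqref{eqChain1} with $r=2$ and with $r=1$. Up to errors $O(\eps^\ell)$,
\[\E[V_\ell^2V_\ell^1]=2\E[V_\ell^2R_{13}^p]-\E[V_\ell^2R_{12}^p]=\E[V_\ell^1R_{12}^p]=\E[(V_\ell^1)^2].\]
This is \eqref{eqChain2}.
\end{proof}

\subsection{The partition of the replicas}
Write $l\sim l'$ if $m^l$ and $m^{l'}$ belong to the same lump. Equivalently, $|R_{ll'}|>\delta$. Let $n_r=1+|\{2\le l\le r:l\sim1\}|$.

\begin{lemma}\label{LemCRP}
There is a random variable $\theta\in[0,1]$ that is a function of the chain marks of any single replica, the same for all replicas, such that for all $r\ge1$
\begin{equation}\label{eqCRP}
\pr[\,r+1\sim1\,|\,\cF_r\,]=\frac{n_r-\theta}r.
\end{equation}
\end{lemma}
\begin{proof}
Let $q_1=\|m^1\|_2^2$. Let $w$ be the weight of the lump of $m^1$, with $w=0$ if $m^1=0$. Proposition \ref{PropPure} gives
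\[R_{1l}^p=q_1^p\,\one\{l\sim1\}+O(\delta^p).\]
Since $k$ is large, $\delta^p\le\eps^\ell$ and $\eps^{\ell/3}=o((1-\delta)^p)$ as $\ell\to\infty$. Define the $\cF_1$-measurable variable
\[\bar q=\limsup_{\ell\to\infty}|V_\ell^1|^{1/p}.\]

We claim that $q_1=\bar q$ almost surely on the event that $m^1$ is frozen. By \eqref{eqChain1} with $r=1$,
\begin{equation}\label{eqV1}
V_\ell^1=\E[wq_1^p\,|\,\cF_1]+O(\eps^\ell).
\end{equation}
The $p$-th root of this conditional expectation converges to the conditional essential supremum of $q_1$. Hence $\bar q\ge q_1$ if $m^1$ is frozen. Conversely, on the event $1\sim2$ we have $q_1=|R_{12}|$, and \eqref{eqChain1} with $r=2$ gives $|V_\ell^1|\le3q_1^p+O(\eps^\ell)$. So $\bar q\le q_1$ on this event. If $m^1$ is frozen, then almost surely some later replica falls into its lump. The claim follows by exchangeability.

If $\bar q<1-\delta$, set $\theta=1$. If $\bar q\ge1-\delta$, then \eqref{eqV1} and the claim show that $V_\ell^1/\bar q^{\,p}\to\E[w|\cF_1]$. Call this limit $1-\theta$.

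By \eqref{eqChain2} and the Borel--Cantelli lemma, $|V_\ell^1-V_\ell^l|\le\eps^{\ell/3}$ for all large $\ell$, almost surely for each $l$. So all replicas agree on whether $\bar q\ge1-\delta$, and they all give the same $\theta$. If $\bar q<1-\delta$, no replica is frozen and \eqref{eqCRP} is trivial. Otherwise divide \eqref{eqChain1} by $\bar q^{\,p}$ and let $\ell\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropPD}]
Partition the replicas by $\sim$, with replicas in state $0$ forming singletons. By \eqref{eqCRP} and exchangeability, given $\theta$, replica $r+1$ joins an existing block of size $j$ with probability $(j-\theta)/r$. This is the Chinese restaurant process with parameters $(\theta,0)$. For $0<\theta<1$ it has no singletons and its block frequencies have law $\PD(\theta)$ \cite[Theorem 3.2]{Pitman}. For $\theta=1$ all blocks are singletons, so $\cG=\delta_0$.

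Let $f$ be a bounded continuous function of finitely many chain marks of $\sigma^1$. The Mecke formula for a single edge $e$ gives
\[\frac1n\E\bck{fH(\sigma^1)}=\alpha\,\E\left[J\,\frac{\bck{f\sigma^1_e(1+t\sigma^1_e)}}{1+t\bck{\sigma_e}}\right]+o(1).\]
Pass to the limit and extend to measurable $f$. Taking $f$ to be a function of $\theta$, we obtain
\[\E[\cE|\theta]=\alpha\,\E\left[J\,\frac{t+\bck y}{1+t\bck y}\,\Big|\,\theta\right],\]
which is \eqref{eqEnergy}.

After symmetrizing in $J$, the integrand becomes $Jt(1-\bck y^2)/(1-t^2\bck y^2)$. Moreover,
\[\E[\bck y^2|\theta]=\E[R_{12}^k|\theta]\ge(1-\theta)(1-\delta)^k.\]
Hence $\E[\cE|\theta]\le C(\theta+k\delta)$. But $\cE\ge c$ by Proposition \ref{PropGap}. So $\theta\ge\theta_0$ for a constant $\theta_0>0$.
\end{proof}

\section{Survey propagation}\label{SecSP}

\noindent\emph{Throughout this section $\theta\in[\theta_0,1]$.}

\medskip
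Put $\zeta_\theta(S)=2\prod_{a\in S}\sech(\theta\beta J_a)$. For an unweighted star,
\begin{equation}\label{eqzeta}
\E\zeta_\theta(S)=2\exp\bigl(-d\,\E[1-\sech(\theta\beta J)]\bigr)\le e^{-ck}.
\end{equation}
If all leaves carry the survey $\nu$, then $X=\cosh h$ and $m_0=\tanh h$, where $h=\beta\sum_aJ_ay_a$ and the $y_a$ are uniform signs. Since $\cosh^\theta h\,(1-|\tanh h|)\le1$ and $\cosh^\theta h\ge\frac12\cosh(\theta h)$, we get
\begin{equation}\label{eqnu}
D(\SP_\theta(\nu,\ldots,\nu))\le\zeta_\theta(S).
\end{equation}

\begin{lemma}\label{LemLip}
For any star and any surveys $\bP,\bP'$ at its leaves, $D(\SP_\theta(\bP),\SP_\theta(\bP'))$ is at most
\[\sum_{a,i}K_aD(P_{ai},P'_{ai})\Bigl(\zeta_\theta(S-a)+\sum_{(b,j)\ne(a,i)}K_b\bigl(D(P_{bj})+D(P'_{bj})\bigr)\Bigr).\]
\end{lemma}
\begin{proof}
First change only the survey at the leaf $(a,i)$. Let $P^-$ be the output of $\SP_\theta$ on $S-a$, and let $(a,i')$ be another leaf of $a$. Write $z=t_ay_a$. The output on $S$ is the law of
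\[m_0=\frac{u+z}{1+uz}\quad\text{under the normalization of}\quad(1+uz)^\theta\,P^-(\mathrm du)\prod_jP_{aj}(\mathrm dm_{aj}).\]
Let $f$ be $1$-Lipschitz with $f(1)+f(-1)=0$. Let $g_f(m_{ai})$ be the integral of $(1+uz)^\theta f(m_0)$ over all variables except $m_{ai}$. We claim that $g_f$ and its Lipschitz constant are bounded by
\[K_a\min\{1,\ D(P^-)+D(P_{ai'})\}.\]

The bound $K_a$ is immediate. For the other bound write $f(m_0)=f(u)+[f(m_0)-f(u)]$. We have $m_0-u=z(1-u^2)/(1+uz)$. So the bracket and its Lipschitz constant in $z$ are at most $K_a(1-u^2)$, and $\int(1-u^2)\dd P^-\le2D(P^-)$. The term $(1+uz)^\theta f(u)$ and its derivative in $m_{ai}$ are $K_a$-Lipschitz in $(u,m_{ai'})$. Their integrals vanish when $P^-=P_{ai'}=\nu$. This proves the claim.

The normalizing integral is at least $1/K_a$, and its integrand is $K_a$-Lipschitz in $m_{ai}$. By Kantorovich duality the output therefore moves by at most
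\begin{equation}\label{eqOneLeaf}
K_aD(P_{ai},P'_{ai})\min\{1,\ D(P^-)+D(P_{ai'})\}.
\end{equation}
Using \eqref{eqOneLeaf} with the bound $1$, leaf by leaf, together with \eqref{eqnu}, we get
\[D(P^-)\le\zeta_\theta(S-a)+\sum_{b\ne a}\sum_jK_bD(P_{bj}).\]
Now pass from $\bP$ to $\bP'$ one leaf at a time and apply \eqref{eqOneLeaf} at each step.
\end{proof}

\begin{corollary}\label{CorContr}
Suppose that each leaf carries a pair $(P,P')$ of surveys. Assume that, given some background randomness and before reweighting, these pairs are i.i.d.\ and independent of the couplings, with $\E D(P,P')=\Delta$ and $\E[D(P)+D(P')]\le\eta$. If $\Eh$ has a density that satisfies \eqref{eqDist}, then
\[\Eh\,D(\SP_\theta(\bP),\SP_\theta(\bP'))\le Ck^2\,\Eh\bigl[\Delta\,(\zeta_\theta(S)+k^2\eta)\bigr].\]
\end{corollary}
\begin{proof}
Apply \eqref{eqMecke} to the sum over $a$ in Lemma \ref{LemLip}, and once more to the sum over $b\ne a$. For $b=a$ use that distinct leaves of a fresh edge are independent.
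\end{proof}

\begin{proof}[Proof of Proposition \ref{PropSP}]
Let $\eta_0=e^{-ck}$ be the bound in \eqref{eqzeta}. We use Corollary \ref{CorContr} without reweighting. If the leaves satisfy $\E D(P)\le2\eta_0$, then comparison with $\nu$ gives $\E D(\SP_\theta(\bP))\le\eta_0+Ck^4\eta_0^2\le2\eta_0$. For two such families of surveys, $\SP_\theta$ reduces the mean distance by a factor of at least two. Hence the iteration converges in $L^1$, and the limit satisfies the recursion and $\E D(P_\theta(T))\le2\eta_0$. The limit is symmetric because $\SP_\theta$ preserves symmetry.

To compare symmetric surveys it suffices to test with even $1$-Lipschitz functions $f$ with $f(1)=0$. For these $|f(m)|\le1-|m|$. The derivative of $\int f\dd\SP_\theta(\bP)$ in $\theta$ is the covariance of $f(m_0)$ and $\ln X$ under the reweighted measure. So it is at most $2\beta\sum_a|J_a|\cdot D(\SP_\theta(\bP))$ in absolute value. By Cauchy--Schwarz the mean of this bound is at most $Ck\sqrt{\eta_0}$. Consequently,
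\[\E D(P_\theta(T),P_{\theta'}(T))\le\tfrac12\E D(P_\theta(T),P_{\theta'}(T))+Ck\sqrt{\eta_0}\,|\theta-\theta'|,\]
which gives the second estimate.

Finally, regard the right side of \eqref{eqe} as a function of $\theta$ and of the $k$ surveys separately. This function and its $\theta$-derivative are $C$-Lipschitz in each survey with respect to $\E D$. If all surveys equal $\nu$, the function is $\alpha\E[J\tanh(\theta\beta J)]$, whose derivative is at least $c$. So for $\theta'<\theta$ the two estimates give $e(\theta)-e(\theta')\ge(c-Cke^{-ck})(\theta-\theta')>0$.
\end{proof}

\section{Independence of the pure states}\label{SecInd}

\noindent\emph{Throughout this section all expectations are restricted to the event $\theta<1$.}

\subsection{Outline}
Let $w$ be the weight of the lump of $m^1$, and let $\cG^-$ be $\cG$ conditioned on the other lumps. Let $\cR$ be the $\sigma$-algebra on $[0,1]$ generated by $T(\cdot)$ and by the states in all other lumps. Let $P_x$ be the conditional law of $m^1(x)$ given $\cR$. We will show that
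\[\Delta=\int_0^1D\bigl(P_x,P_\theta(T(x))\bigr)\dd x\]
vanishes. The parameter of a Poisson--Dirichlet sequence satisfies $\theta=\lim_i\ln i/\ln(1/w_i)$. So $\theta$ is a function of $\cG^-$, and both $\theta$ and $\Delta$ are conserved.

The first step is an invariance of the type in \cite[Chapter 2]{PanBook}. For $u\in\mathbb R$ put $Y_u=we^u+1-w$. Obtain $\cG_u$ from $\cG$ by multiplying the weight of the lump of $m^1$ by $e^u$ and normalizing.

\begin{lemma}\label{LemInv}
For every $F\ge0$ and every $u\in\mathbb R$,
\[\E\bck{F(\cG,m^1)}=\E\bck{F(\cG_u,m^1)\,e^{u(1-\theta)}/Y_u}.\]
\end{lemma}
\begin{proof}
It suffices to compare the laws of the arrays. So let $f$ be bounded and $\cF_r$-measurable. We must show that $\varphi(u)=\E\langle fe^{u(n_r-\theta)}Y_u^{-r}\rangle$ is constant. Put $I_r=n_r-\theta-r\one\{r+1\sim1\}$. Differentiating repeatedly gives
\[\varphi^{(j)}(0)=\E\bck{fI_rI_{r+1}\cdots I_{r+j-1}}.\]
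This vanishes for $j\ge1$, because $\E[I_r|\cF_r]=0$ by \eqref{eqCRP}. As $\varphi$ is analytic on $\mathbb R$, it is constant.
\end{proof}

The pair $(\cG^-,m^1)$ does not change when $\cG$ is replaced by $\cG_u$. Hence Lemma \ref{LemInv} implies
\begin{equation}\label{eqBeta}
\E[e^u/Y_u\,|\,\cG^-,m^1]=e^{u\theta}.
\end{equation}
By continuity this holds almost surely for all $u$ simultaneously.

\subsection{A rough bound}

\begin{lemma}\label{LemRough}
Almost surely $\int_0^1D(P_x)\dd x\le3\sqrt\delta$.
\end{lemma}
\begin{proof}
Fix $r\ge2$, a number $\gamma>\sqrt\delta$ and a bounded function $\psi$ of $(T(x),m^2(x),\ldots,m^r(x))$. Let $B$ be the event that $1\not\sim l$ for all $2\le l\le r$ and that $|\int m^1\psi|>\gamma\|\psi\|_2$.

Suppose that $N$ lumps satisfy this inequality, and choose a state with $\int m\psi>0$ from each. By Proposition \ref{PropPure} the average of these states has squared norm at most $\delta+1/N$. So $N\le1/(\gamma^2-\delta)$. It follows that $\E\bck{\one_B/w}<\infty$.

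Apply Lemma \ref{LemInv} with $u<0$ to the average of $\one_B/w$ over the replicas $2,\ldots,r$. Since $Y_u\le1$,
\[\E\bck{\one_B/w}=\E\bck{(\one_B/w)\,e^{-u\theta}\,Y_u^{-(r-1)}}\ge e^{|u|\theta_0}\,\E\bck{\one_B/w}.\]
Thus $B$ has probability zero. Every other lump is eventually sampled, so countably many such functions $\psi$ are dense in $L^2(\cR)$. Hence the conditional expectation of $m^1$ given $\cR$ has $L^2$-norm at most $\sqrt\delta$.

Finally, any survey satisfies $D(P)\le2\int(1-|m|)\dd P+|\int m\dd P|$, and $\int(1-|m^1|)\dd x\le\delta$.
\end{proof}

\subsection{Proof of Proposition \ref{PropInd}}
Use the representation of Lemma \ref{LemCavity}. The results above apply to the limit $\cG'$ as well. Let $w'$ be the weight of the lump of $m^1$ in $\cG'$, and let $\bar X$ be the average of $X$ over $(\cG')^-$. The density that defines $\Eh$ is
\[\frac{X(m^1)}{w'X(m^1)+(1-w')\bar X}.\]
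Apply \eqref{eqBeta} to $\cG'$ with $e^u=X(m^1)/\bar X$. It shows that, for functions that do not involve $w'$, we may replace this density by
\begin{equation}\label{eqDensity}
\bigl(X(m^1)/\bar X\bigr)^\theta.
\end{equation}
The new density also satisfies \eqref{eqDist}.

The \emph{outside data} of a site are its tree and the values at that site of all states outside the lump of $m^1$. Let $\cH$ be generated by $(\cG^-,m^1)$ and the outside data of site $0$. Let $\cH'$ be generated by $((\cG')^-,m^1)$, the couplings of the star and the outside data of its leaves. As in Section \ref{SecStart}, pairs such as $(\cG^-,m^1)$ are understood up to relabelling of $[0,1]$.

We compute the conditional law of $m_0^1$ given each of these $\sigma$-algebras.
\begin{itemize}
\item In the original description of the limit, $x_0$ is a uniform site. So given $\cH$ the law of $m_0^1=m^1(x_0)$ is $P_{x_0}$.
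\item Given $\cH'$ and before reweighting, the values $m^1(x_{ai})$ are independent with laws $P_{x_{ai}}$. The quantity $\bar X$ is $\cH'$-measurable. So by \eqref{eqDensity} the law of $m_0^1$ given $\cH'$ is $\SP_\theta((P_{x_{ai}})_{a,i})$.
\end{itemize}
The data in $\cH'$ determine $\cG^-$, the tree $T_0$ and the values $m_0$ of all outside states. Thus $\cH\subset\cH'$, and $P_{x_0}$ is the conditional mean of $\SP_\theta((P_{x_{ai}}))$ given $\cH$. Furthermore, $P_\theta(T_0)=\SP_\theta((P_\theta(T(x_{ai}))))$ is $\cH$-measurable. By the convexity of $D$,
\[\E\bck\Delta\le\Eh\,D\Bigl(\SP_\theta\bigl((P_{x_{ai}})\bigr),\ \SP_\theta\bigl((P_\theta(T(x_{ai})))\bigr)\Bigr).\]

Now apply Corollary \ref{CorContr}. By Lemma \ref{LemRough} and Proposition \ref{PropSP} we may take $\eta=e^{-ck}$. Since $\Delta$ and $\theta$ are conserved and $T(x_0)$ has the Galton--Watson law, \eqref{eqCav} and \eqref{eqzeta} give $\Eh[\Delta\zeta_\theta(S)]\le e^{-ck}\,\E\bck\Delta$. Altogether,
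\[\E\bck\Delta\le Ck^4e^{-ck}\,\E\bck\Delta,\]
and so $\Delta=0$ almost surely.

Every lump has positive weight. Hence, for every lump, the law of its value at a uniform site $x$, given $T(x)$ and the values of all other lumps, is $P_\theta(T(x))$. This proves the proposition.\qed

\end{document}
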